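# The Shannon–McMillan–Breiman theorem along almost balls in arbitrary groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Gamma$ be any countably infinite group. We construct increasing sequences of finite sets $F_n\subset\Gamma$, independent of any action, with the following features.

- In every probability measure preserving (p.m.p.) action of $\Gamma$, and for every countable partition $\mathcal P$ of finite Shannon entropy, the normalized information functions of $\bigvee_{g\in F_n}g\mathcal P$ converge almost everywhere and in $L^1$. The limit is constant if the action is ergodic.
- If $\Gamma$ is finitely generated, $F_n$ can be placed between the word-metric balls of radii $r_n$ and $r_n+\omega(r_n)$, for any prescribed function $\omega$ tending to infinity. In general $\omega$ cannot be bounded.
- Alternatively, the $F_n$ can be taken to be all the balls of a proper left-invariant metric. In a finitely generated non-amenable group, they can be taken to be a sequence of balls of a left-invariant metric bi-Lipschitz to the word metric.

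Thus every countable group has a Shannon–McMillan–Breiman theorem along a fixed sequence of sets, with no auxiliary probability space and no mixing hypothesis. This solves a problem raised by Nevo and Pogorzelski. For free ergodic actions, Seward's inequality identifies the infimum of the limits over generating partitions with the Rokhlin entropy. The method also yields a subadditive ergodic theorem for all countable groups.

**Keywords:** entropy equipartition, non-amenable groups, metric balls, Rokhlin entropy, subadditive ergodic theorem, full group $C^*$-algebra.

## 1. Introduction

### 1.1. The theorem for a single transformation

Let $(X,\mu)$ be a standard probability space and $\mathcal P$ a countable measurable partition, and write $\mathcal P(x)$ for the atom containing $x$. The information function and the Shannon entropy of $\mathcal P$ are
$$\mathcal J(\mathcal P)(x)=-\log\mu(\mathcal P(x)),\qquad H(\mathcal P)=\int_X\mathcal J(\mathcal P)\,d\mu .$$
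Suppose that $H(\mathcal P)<\infty$ and that $T$ is an ergodic p.m.p. transformation. By the Shannon–McMillan–Breiman theorem, $\frac1n\mathcal J\big(\bigvee_{k<n}T^{-k}\mathcal P\big)$ converges almost everywhere and in $L^1$ to the entropy of the process. So, on the exponential scale, typical atoms of the refined partition all have the same measure.

### 1.2. The theorem for amenable groups

Now let a countable group $\Gamma$ act on $X$ preserving $\mu$. For finite $F\subset\Gamma$ put $\mathcal P^F=\bigvee_{g\in F}g\mathcal P$. Given finite sets $F_n$, one may ask whether the numbers
$$\frac{H(\mathcal P^{F_n})}{|F_n|}\tag{1.1}$$
converge, and whether the functions
$$\frac{\mathcal J(\mathcal P^{F_n})}{|F_n|}\tag{1.2}$$
converge in the mean or almost everywhere. For amenable groups the following is known.

- Mean convergence holds along Følner sequences (Kieffer [Kie75]).
- Pointwise convergence holds along regular Følner sequences (Ornstein–Weiss [OW83]).
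- Pointwise convergence holds along tempered Følner sequences (Lindenstrauss [Li01], Weiss [We03]). In particular, every amenable group has one sequence that serves all of its actions.

### 1.3. Variable sets and fixed sets in non-amenable groups

Beyond amenable groups, the general results use sets $F_n(y)$ that depend on a point $y$ of an auxiliary probability space. Kifer [Ki86] used random walk trajectories. Nevo and Pogorzelski used classes of hyperfinite equivalence relations [NP17], building on the orbital entropy of Danilenko and Park [Da01, DP02], and then almost geodesic segments in hyperbolic groups [NP23]. These theorems hold for almost every $y$, and they require a skew extension of the action to be ergodic.

For fixed sets there are results on regular trees, for processes invariant under all parity-preserving automorphisms. See Berger–Ye [BY90] and, for pointwise convergence along spheres under a quantitative mixing condition, Pogorzelski–Zimmermann [PZ]. These hypotheses are much stronger than invariance under a countable group.

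In [NP23, §1.2], Nevo and Pogorzelski point out that even the convergence of (1.1) was unknown for every fixed sequence in every non-amenable group, apart from sequences inside amenable subgroups. They single out the balls of left-invariant metrics. We show that in every countable group there are fixed sequences, and also metrics, for which (1.1) and (1.2) converge in all of the above senses.

## 2. Main results

Throughout, $\Gamma$ is countably infinite.

**Definition 2.1.** A sequence $(F_n)$ of non-empty finite subsets of $\Gamma$ is an *SMB sequence* if, for every p.m.p. action of $\Gamma$ and every countable partition $\mathcal P$ with $H(\mathcal P)<\infty$, the functions (1.2) converge almost everywhere and in $L^1$ to a $\Gamma$-invariant function.

For such a sequence the limit
$$\mathfrak h_{\mathcal P}=\lim_{n\to\infty}\frac{H(\mathcal P^{F_n})}{|F_n|}$$
exists. In an ergodic action, (1.2) converges to the constant $\mathfrak h_{\mathcal P}$.

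### 2.1. Convergence of information along almost balls

When $\Gamma$ is finitely generated, fix any finite symmetric generating set. Let $d_S$ be the word metric and $B_r$ the closed ball of radius $r$ about $e$, and put $\operatorname{gr}(\Gamma)=\lim_r\frac1r\log|B_r|$.

**Theorem 2.2.** *Let $\Gamma$ be finitely generated, and let $\omega:\mathbb N\to[0,\infty)$ tend to infinity. There are radii $r_n\to\infty$ and an increasing SMB sequence $(F_n)$ with*
$$B_{r_n}\subset F_n\subset B_{r_n+\omega(r_n)}\qquad(n\ge1).\tag{2.1}$$

The function $\omega$ may grow arbitrarily slowly. For a statement covering all groups this is best possible.

**Proposition 2.3.** *Let $\Gamma=\mathbb F_2\times\mathbb Z$ with its standard generators, and let $k\ge0$ be an integer. No sequence with $B_{r_n}\subset F_n\subset B_{r_n+k}$ and $r_n\to\infty$ is an SMB sequence.*

### 2.2. Convergence of information along metric balls

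The amenable radical of $\Gamma$ is its largest amenable normal subgroup. The growth of a quotient is computed using the images of the generators.

**Theorem 2.4.**

(a) *Every countably infinite group has a proper, integer-valued, left-invariant metric whose balls about $e$ of radii $1,2,3,\dots$ form an SMB sequence. If the group is amenable, these balls can be taken to be a Følner sequence.*

(b) *Let $\Gamma$ be finitely generated and non-amenable, with amenable radical $N$, and let $\Lambda>\operatorname{gr}(\Gamma)/\operatorname{gr}(\Gamma/N)$. There are a left-invariant metric $d$ with*
$$d\le d_S\le\Lambda d$$
*and radii $r_n\to\infty$ such that the $d$-balls of radii $r_n$ about $e$ form an SMB sequence.*

In the amenable case of (a), $\mathfrak h_{\mathcal P}$ is the classical entropy of the partition.

In (b), every $\Lambda>1$ is allowed when $N$ is finite. This covers all non-elementary hyperbolic groups and the groups $\mathrm{SL}_n(\mathbb Z)$, $n\ge2$. Every $\Lambda>1$ is also allowed for $\mathbb F_2\times\mathbb Z$, where Proposition 2.3 rules out $\Lambda=1$.

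### 2.3. Properties of the limit, and subadditive processes

A *subadditive process* on a p.m.p. action is a family of real functions $f_F\in L^1(X)$, indexed by the non-empty finite sets $F\subset\Gamma$, such that
$$f_{gF}(x)=f_F(g^{-1}x),\qquad f_{E\cup F}\le f_E+f_F\quad\text{when }E\cap F=\emptyset .$$

**Theorem 2.5.** *Let $F_0\subset\Gamma$ be finite and non-empty, and let $0<\eta\le1$. There is an increasing SMB sequence $(F_n)_{n\ge0}$, beginning with $F_0$ and exhausting $\Gamma$, such that the following hold in every p.m.p. action.*

(a) *If $H(\mathcal P)<\infty$, then $|F_n|\,\mathfrak h_{\mathcal P}\le H(\mathcal P^{F_n})+2^{-n}\eta H(\mathcal P)$ for all $n\ge 0$.*

(b) *If $H(\mathcal P)<\infty$, then $\mathfrak h_{\mathcal P}=H(\mathcal P)$ if and only if the translates $g\mathcal P$, $g\in\Gamma$, are independent.*

(c) *If $(f_F)$ is a subadditive process with $\inf_n|F_n|^{-1}\int f_{F_n}\,d\mu>-\infty$, then $f_{F_n}/|F_n|$ converges almost everywhere and in $L^1$ to an invariant function.*

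*If $\Gamma$ is finitely generated of exponential growth, the sequence can be chosen to satisfy (2.1) as well.*

Part (b) shows that the limit detects every dependence in the process, as classical entropy does. Part (c) is a form of Kingman's theorem; for amenable groups compare [DGZ14].

### 2.4. Rokhlin entropy and equipartition

The Rokhlin entropy $h^{\rm Rok}$ of an ergodic action is the infimum of $H(\mathcal P)$ over all countable generating partitions. Seward [Se16, Thm. 1.5] proved that if the action is ergodic and essentially free, then
$$h^{\rm Rok}\le H(\mathcal P^F)/|F|\tag{2.2}$$
for every countable generating partition $\mathcal P$ and every non-empty finite $F\subset\Gamma$. Nevo and Pogorzelski used (2.2) to identify the infimum of their orbital entropies. Their argument now gives a statement with no auxiliary system.

**Corollary 2.6.** *Let $(F_n)$ be any SMB sequence in $\Gamma$. For every essentially free ergodic p.m.p. action of finite Rokhlin entropy,*
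$$h^{\rm Rok}=\inf\{\mathfrak h_{\mathcal P}:\ \mathcal P\text{ generating},\ H(\mathcal P)<\infty\}.$$
*For every $\epsilon>0$ there is a generating partition $\mathcal P$ such that, for almost every $x$ and all sufficiently large $n$,*
$$e^{-|F_n|(h^{\rm Rok}+\epsilon)}\le\mu\big(\mathcal P^{F_n}(x)\big)\le e^{-|F_n|(h^{\rm Rok}-\epsilon)}.$$

*Proof.* By (2.2) and subadditivity, $h^{\rm Rok}\le\mathfrak h_{\mathcal P}\le H(\mathcal P)$ for generating $\mathcal P$ of finite entropy. Take the infimum. For the second assertion choose $\mathcal P$ with $H(\mathcal P)<h^{\rm Rok}+\epsilon$. ∎

**Remark 2.7.** The number $\mathfrak h_{\mathcal P}$ is attached to the sequence, just as orbital entropy is attached to a cocycle. By Theorem 2.5(a) with $n=0$, its infimum over all SMB sequences is $\inf_FH(\mathcal P^F)/|F|$, the quantity that enters the finitary entropy of [NP17, NP23]. Our sequences grow very fast, and we make no assertion about the sequence of all word-metric balls.

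## 3. Spectral invariance and admissible sequences

In the amenable theory, a large Følner set is almost tiled by smaller ones, and the centres of the tiles are well distributed. We keep both features, but we measure the distribution of the centres in the norm of the full group $C^*$-algebra. In that norm every group has almost invariant probability measures.

### 3.1. Spectrally invariant measures

We write convolution in $\ell^1(\Gamma)$ as a product and identify $g$ with the point mass at $g$. The uniform probability measure on a finite set $F$ is $\beta_F$, and $\check\sigma(g)=\sigma(g^{-1})$. For real $\sigma\in\ell^1(\Gamma)$ put
$$\|\sigma\|_*=\sup_\pi\|\pi(\sigma)\|,\qquad\pi(\sigma)=\sum_g\sigma(g)\pi(g),$$
where $\pi$ ranges over the unitary representations of $\Gamma$. This norm is submultiplicative, and
$$|\sigma(\Gamma)|\le\|\sigma\|_*=\|\check\sigma\|_*\le\|\sigma\|_1 .$$

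**Definition 3.1.** Let $K\subset\Gamma$ be finite with $e\in K$, and let $0<\epsilon\le1$. A finitely supported probability measure $\tau$ is *spectrally $(K,\epsilon)$-invariant* if $\|g\tau h-\tau\|_*\le\epsilon$ for all $g,h\in K$.

By convexity, such a measure satisfies
$$\|\alpha\tau\alpha'-\tau\|_*\le\epsilon\quad\text{for all probability measures }\alpha,\alpha'\text{ supported in }K.\tag{3.1}$$

### 3.2. Admissible sequences

Fix an enumeration $\gamma_1,\gamma_2,\dots$ of $\Gamma$. Given finitely supported probability measures $\tau_1,\tau_2,\dots$, put
$$S_n=\{e,\gamma_1,\dots,\gamma_n\}\cup\bigcup_{j<n}\operatorname{supp}\tau_j,\qquad K_n=S_n^{\,3^n},\qquad\epsilon_n=\frac{4^{-n}}{|K_n|}.$$
Both $K_n$ and $\epsilon_n$ depend only on $\tau_1,\dots,\tau_{n-1}$. The sets $K_n$ increase to $\Gamma$, and
$$K_n\,(\operatorname{supp}\tau_n)\,K_n\subset K_{n+1}.\tag{3.2}$$

**Definition 3.2.** The sequence $(\tau_n)_{n\ge1}$ is *rapid* if each $\tau_n$ is spectrally $(K_n,\epsilon_n)$-invariant. A sequence $(F_n)_{n\ge0}$ of non-empty finite sets is *admissible* if $\sum_n|F_n|^{-1}<\infty$ and, for some rapid sequence $(\tau_n)$,
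$$\sum_{n\ge1}\|\beta_{F_n}-\tau_n\beta_{F_{n-1}}\|_1<\infty .$$

If $E\subset F$, then $\|\beta_F-\beta_E\|_1=2|F\setminus E|/|F|$. This gives the following.

**Remark 3.3.** If $(E_n)$ is admissible, $E_n\subset F_n$, and $\sum_n|F_n\setminus E_n|/|F_n|<\infty$, then $(F_n)$ is admissible.

In §4 we construct the tilings that produce admissible sequences. In §5 we prove that every admissible sequence is an SMB sequence.

### 3.3. Relation to earlier methods

Several ingredients come from earlier work.

- Nested families of disjoint translates are familiar from rank-one constructions [dJ98].
- The norm estimate (4.2) is the mechanism behind the derandomized squaring of Rozenman and Vadhan [RV05].
- Switching elements were introduced by Frisch, Hartman, Tamuz and Vahidi Ferdowsi [FHTV19]; see also [EK23]. Lemma 4.3 is a syndetic version of their existence.
- The domination in Lemma 5.3 adapts an idea that Chakraborty, Xia and Zacharias [CXZ25] used for Følner sets in amenable groups.
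- On $\mathbb Z$, LaVictoire [LV09] showed that measures which are asymptotically invariant in the Fourier sense have a subsequence satisfying the pointwise ergodic theorem in $L^1$. This is a precursor of Theorem 5.2.
- Inequality (5.5) is the generalized Hölder inequality of Finner [Fi92] and Friedgut [Fr04].

## 4. Tilings with spectrally invariant centres

If the translates $cF$, $c\in C$, are disjoint, then $\|\beta_Cg-\beta_C\|_1=2$ for every $g\ne e$ in $FF^{-1}$. We show that $\beta_C$ can nevertheless be as spectrally invariant as we wish.

### 4.1. Random thinning

**Lemma 4.1.** *Let $K$ and $\epsilon$ be as in Definition 3.1. There is a finite symmetric set $L\ni e$ such that for every $\Delta\ge1$ there are $M\in\mathbb N$ and $\delta_0>0$ with the following property.*

*Let $A,U\subset\Gamma$ be finite with $|A|,|U|\ge M$, and let $\mathcal G$ be a graph on $A\times U$ with all degrees at most $\Delta$. Then there are an independent set $I$ of $\mathcal G$ with $|I|\ge\delta_0|A||U|$, and elements $c(a,u)\in LauL$ for $(a,u)\in I$, such that*
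$$\tau=\frac1{|I|}\sum_{(a,u)\in I}c(a,u)$$
*is spectrally $(K,\epsilon)$-invariant.*

*Proof.* **Step 1.** Put $S=K\cup K^{-1}$ and $\rho=\frac1N\sum_{i=0}^{N-1}\beta_S^{\,i}$, so that $\|\rho-\beta_S\rho\|_1\le2/N$. Let $v$ be a unit vector in a unitary representation $\pi$, and let $w=\pi(\rho)v$. Then
$$\frac1{|S|}\sum_{g\in S}\|\pi(g)w-w\|^2=2\operatorname{Re}\langle w-\pi(\beta_S)w,w\rangle\le\frac4N .$$
Hence for large $N$ we have $\|g\rho-\rho\|_*\le\epsilon/4$ for all $g\in S$. Since $\check\rho=\rho$, also $\|\rho g-\rho\|_*\le\epsilon/4$. Fix such an $N$ and put $L=\operatorname{supp}\rho$. For any $A$ and $U$, the measure
$$\nu=\rho\,\beta_A\beta_U\,\rho$$
is then spectrally $(K,\epsilon/2)$-invariant.

**Step 2.** Put $p=\epsilon/(16\Delta)$, and choose $M$ with $|L|^2p^{-1}(2/M)^{1/4}\le\epsilon/16$. Label the vertices $(a,u)$ independently. A vertex receives the label $(g,h)\in L\times L$ with probability $p\rho(g)\rho(h)$, and no label with probability $1-p$. If its label is $(g,h)$, put $c(a,u)=gauh$. Define
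$$\sigma=\frac1{p|A||U|}\sum_{(a,u)\text{ labelled}}c(a,u).$$
Let $\Xi^{g,h}$ be the $A\times U$ matrix whose $(a,u)$ entry is the indicator that $(a,u)$ has label $(g,h)$, minus $p\rho(g)\rho(h)$. Then
$$\sigma-\nu=\frac1{p|A||U|}\sum_{g,h\in L}g\Big(\sum_{a,u}\Xi^{g,h}_{a,u}\,au\Big)h .\tag{4.1}$$
Every real $A\times U$ matrix $\Xi$, with operator norm $\|\Xi\|$, satisfies
$$\Big\|\sum_{a,u}\Xi_{a,u}\,au\Big\|_*\le\|\Xi\|\,(|A||U|)^{1/2}.\tag{4.2}$$
Indeed, for unit vectors $v,w$, the number $\sum_{a,u}\Xi_{a,u}\langle\pi(au)v,w\rangle$ is the inner product of $(\Xi\otimes\mathrm{Id})(\pi(u)v)_{u\in U}$ with $(\pi(a)^{-1}w)_{a\in A}$.

The entries of $\Xi=\Xi^{g,h}$ are independent, centred and bounded by $1$. In
$$\operatorname{tr}(\Xi\Xi^T)^2=\sum_{a,a',u,u'}\Xi_{a,u}\Xi_{a',u}\Xi_{a',u'}\Xi_{a,u'}$$
only the terms with $a=a'$ or $u=u'$ can have non-zero mean. Therefore
$$\mathbb E\|\Xi\|^4\le|A||U|^2+|A|^2|U|\le2|A|^2|U|^2/M .$$
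Together with (4.1) and (4.2), this gives $\mathbb E\|\sigma-\nu\|_*\le\epsilon/16$.

**Step 3.** Let $I$ be the set of labelled vertices with no labelled neighbour, and let $\sigma'$ be the part of $\sigma$ contributed by $I$. A given vertex is labelled and has a labelled neighbour with probability at most $p^2\Delta$. So $\mathbb E\|\sigma-\sigma'\|_1\le p\Delta=\epsilon/16$.

Fix an outcome with $\|\sigma'-\nu\|_*\le\epsilon/8$. The total mass $|I|/(p|A||U|)$ of $\sigma'$ then differs from $1$ by at most $\epsilon/8$. Hence $|I|\ge\frac p2|A||U|$, and the normalization $\tau$ of $\sigma'$ satisfies $\|\tau-\nu\|_*\le\epsilon/4$. By Step 1, $\tau$ is spectrally $(K,\epsilon)$-invariant. Take $\delta_0=p/2$. ∎

### 4.2. One-sided tilings

In the next statement it is essential that $V$ and $\delta$ do not depend on $W$.

**Proposition 4.2.** *Let $F\subset\Gamma$ be finite and non-empty, and let $K,\epsilon$ be as in Definition 3.1. There are a finite set $V$ and $\delta>0$ such that, for every finite $W\subset\Gamma$ of sufficiently large cardinality, there is $C\subset VWV$ with the following properties:*

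1. $|C|\ge\delta|W|$;
2. *the translates $cF$, $c\in C$, are pairwise disjoint;*
3. *$\beta_C$ is spectrally $(K,\epsilon)$-invariant.*

*Proof.* Take $L$ from Lemma 4.1, put $\Delta=|L|^4|F|^2$, and take the corresponding $M$ and $\delta_0$. Fix any $A\subset\Gamma$ with $|A|=M$.

Suppose $|W|\ge M^3$. Let $U\subset W$ be maximal subject to the sets $Au$, $u\in U$, being pairwise disjoint. Then $W\subset A^{-1}AU$, so $|U|\ge|W|/M^2\ge M$. The products $au$ are all distinct.

Join distinct vertices $(a,u)$ and $(a',u')$ if $LauLF$ meets $La'u'LF$. In that case $a'u'\in L^2auLFF^{-1}L$, so all degrees are at most $\Delta$. Apply Lemma 4.1 and put $C=\{c(a,u):(a,u)\in I\}$. Since $I$ is independent, the sets $c(a,u)F$ are pairwise disjoint. In particular $|C|=|I|$ and $\tau=\beta_C$. Take $V=LA\cup L$ and $\delta=\delta_0/M$. ∎

### 4.3. Two-sided tilings

Metric balls are symmetric, so for Theorem 2.4 we need a symmetric version of Proposition 4.2. A group is *ICC* if it is infinite and the centralizer $Z(w)$ of every $w\ne e$ has infinite index.

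Let $T$ be a finite subset of a group. Call $z$ *$T$-switching* if, for $t,t'\in T$, the equation $tzt'=z$ forces $t=t'=e$, and the equation $tzt'=z^{-1}$ never holds.

**Lemma 4.3.** *Let $Q$ be an ICC group and $T\subset Q$ a finite set. There is a finite $Y\subset Q$ such that $Yz$ contains a $T$-switching element for every $z\in Q$.*

*Proof.* Let $J=\{x\in Q:x^2=e\}$. If $tzt'=z$ and $(t,t')\ne(e,e)$, then $t\ne e$, and the solutions $z$ lie in a single right coset of $Z(t)$. The equation $tzt'=z^{-1}$ is equivalent to $(zt)^2=w$, where $w=t'^{-1}t$. Its solutions lie in $Z(w)t^{-1}$ if $w\ne e$, and in $Jt^{-1}$ if $w=e$. Thus the non-switching elements are covered by finitely many sets $D_1,\dots,D_k$, with $k\ge1$, each of the form $Z(w)z_0$ with $w\ne e$, or of the form $Jz_0$.

Choose distinct $x_1,\dots,x_{k+1}\in Q$. Let $\Omega\subset Q\setminus\{e\}$ consist of the elements $w$ just listed and the elements $x_{j'}x_j^{-1}$, $j\ne j'$. Put $s=k^{k+1}+1$. Choose $y_1,\dots,y_s$ successively so that, for $i\ne i'$, neither $y_{i'}y_i^{-1}$ nor $y_i^{-1}y_{i'}$ commutes with any element of $\Omega$. At each step we must avoid finitely many cosets of subgroups of infinite index. By B. H. Neumann's lemma [Ne54], such cosets cannot cover $Q$.

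Put $Y=\{y_ix_j\}$, and suppose that no element of $Yz$ is $T$-switching. Colour $(i,j)$ by an index $l$ with $y_ix_jz\in D_l$. Two rows $i\ne i'$ have the same colouring, and within these rows two columns $j\ne j'$ have the same colour. So four elements $y_ix_jz$, $y_{i'}x_jz$, $y_ix_{j'}z$, $y_{i'}x_{j'}z$ lie in one set $D_l$.

If $D_l=Z(w)z_0$, then $y_{i'}y_i^{-1}\in Z(w)$, a contradiction. If $D_l=Jz_0$, put
$$v=y_ix_jzz_0^{-1},\qquad p=y_{i'}y_i^{-1},\qquad q=y_ix_{j'}x_j^{-1}y_i^{-1}.$$
Then $v$, $pv$, $qv$ and $pqv$ all lie in $J$. Hence conjugation by $v$ inverts each of $p$, $q$ and $pq$, which forces $pq=qp$. Conjugating by $y_i^{-1}$ shows that $y_i^{-1}y_{i'}$ commutes with $x_{j'}x_j^{-1}$, again a contradiction. ∎

Now let $g\mapsto\bar g$ be a homomorphism from $\Gamma$ onto an ICC group $Q$. Call a subset of $\Gamma$ *transversal* if it maps injectively to $Q$.

**Proposition 4.4.** *Let $E\subset\Gamma$ be finite, non-empty, symmetric and transversal, and let $K,\epsilon$ be as in Definition 3.1. There are a finite set $V$ and $\delta>0$ such that, for every finite transversal $W$ of sufficiently large cardinality, there is a symmetric $C\subset V(W\cup W^{-1})V$ with the following properties:*

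1. $|C|\ge\delta|W|$;
2. *the map $(x,c,x')\mapsto\overline{xcx'}$ is injective on $E\times C\times E$;*
3. *$\beta_E\beta_C$ is spectrally $(K,\epsilon)$-invariant.*

*In particular, $ECE$ is symmetric and transversal, and $\beta_{ECE}=(\beta_E\beta_C)\beta_E$.*

*Proof.* Let $K'$ be a finite symmetric set containing $K\cup KE$. Apply Lemma 4.1 to $(K',\epsilon/2)$ with $\Delta=2|L|^4|E|^4$. Fix a transversal set $A$ with $|A|=M$. Let $T$ be the image in $Q$ of $(E\cup L\cup A\cup A^{-1})^6$, and let $Y\subset\Gamma$ be a lift of the set given by Lemma 4.3.

For some $y\in Y$, at least $|W|/|Y|$ elements of $yW$ have a $T$-switching image. Among these elements choose a maximal set $U$ for which the images of the sets $Au$ are pairwise disjoint. Then $|U|\ge|W|/(|Y|M^2)$, which is at least $M$ for large $W$. The elements $\overline{au}$ are all distinct.

Join distinct vertices $(a,u)$ and $(a',u')$ if the image of $ELauLE$ meets the image of $ELa'u'LE$ or of $EL(a'u')^{-1}LE$. This relation is symmetric because $E$ and $L$ are symmetric, and all degrees are at most $\Delta$. Take $I$, $c(a,u)$ and $\tau$ from Lemma 4.1, and put
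$$C=\{c(a,u)^{\pm1}:(a,u)\in I\}.$$

We claim that the image of $x\,c(a,u)^{\pm1}x'$, with $x,x'\in E$, determines $x$, $x'$, the vertex and the sign. It determines the vertex because $I$ is independent. Write $c=c(a,u)=gauh$ with $g,h\in L$, and let $x_1,\dots,x_4\in E$.

- If $\overline{x_1cx_2}=\overline{x_3cx_4}$, then $(a^{-1}g^{-1}x_3^{-1}x_1ga)\,u\,(hx_2x_4^{-1}h^{-1})$ has image $\bar u$. Since $\bar u$ is $T$-switching and $E$ is transversal, $x_1=x_3$ and $x_2=x_4$. The case of two negative signs follows by inversion.
- If $\overline{x_1cx_2}=\overline{x_3c^{-1}x_4}$, then $(hx_3^{-1}x_1ga)\,u\,(hx_2x_4^{-1}ga)$ has image $\bar u^{-1}$. This is impossible.

The claim gives (2). It also gives $|C|=2|I|$, hence (1), and $\beta_C=\frac12(\tau+\check\tau)$. Since $K'$ is symmetric, $\beta_C$ is spectrally $(K',\epsilon/2)$-invariant. By (3.1), for $g,h\in K$ both $g\beta_E\beta_Ch$ and $\beta_E\beta_C$ lie within $\epsilon/2$ of $\beta_C$ in the norm $\|\cdot\|_*$. This gives (3). For $V$ take any finite symmetric set containing $LAY\cup L$. ∎

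## 5. The Shannon–McMillan–Breiman theorem for admissible sequences

Fix a p.m.p. action of $\Gamma$ on $(X,\mu)$, and from now on let $\pi(g)f=f\circ g^{-1}$. Let $\Theta$ be the conditional expectation onto the invariant $\sigma$-algebra. Note that $\mathcal J(\mathcal P^{gF})=\pi(g)\mathcal J(\mathcal P^F)$.

**Theorem 5.1.** *Every admissible sequence is an SMB sequence.*

There is no rate of convergence that is uniform over all actions, so pointwise convergence cannot be obtained by passing to a fixed subsequence in a mean theorem. We use instead the following analogue of the convergence theorem for reversed submartingales.

**Theorem 5.2.** *Let $(\tau_n)$ be rapid. Let $f_0,f_1,\dots$ be real functions in $L^1(X)$ such that*
$$\sum_{n\ge1}\big\|(f_n-\pi(\tau_n)f_{n-1})^+\big\|_1<\infty,\qquad\inf_n\int f_n\,d\mu>-\infty .$$
*Then $f_n$ converges almost everywhere and in $L^1$ to an invariant function.*

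### 5.1. Proof of Theorem 5.2

We first replace $\tau_n$ by a nearby measure that satisfies a maximal inequality. For $n\ge2$, put $N=2^n$ and
$$m_n=(1-2/N)^{-1}\sum_{j<n}2^{-j}\tau_j,\qquad\alpha_n=\frac1N\sum_{i=0}^{N-1}m_n^{\,i},\qquad\sigma_n=\alpha_n\tau_n\alpha_n .$$
These are probability measures, and $\alpha_n$ is supported in $K_n$. By (3.1) and (3.2),
$$\|\sigma_n-\tau_n\|_*\le\epsilon_n,\qquad\operatorname{supp}\sigma_n\subset K_{n+1}.\tag{5.1}$$

**Lemma 5.3.** *Let $f\in L^1(X)$.*

(a) *If $\nu_n$ are probability measures with $\|\nu_n-\tau_n\|_*\le\epsilon_n$ for all large $n$, then $\pi(\nu_n)f\to\Theta f$ in $L^1$.*

(b) *$\pi(\sigma_n)f\to\Theta f$ almost everywhere.*

*Proof.* Let $\mathcal D$ be the span of the invariant $L^2$ functions and the functions $\pi(g)\psi-\psi$, with $g\in\Gamma$ and $\psi\in L^2$. It is dense in $L^2$, hence in $L^1$. For large $n$ we have $g\in K_n$, so
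$$\|\pi(\nu_n)(\pi(g)\psi-\psi)\|_2\le\|\nu_ng-\nu_n\|_*\|\psi\|_2\le3\epsilon_n\|\psi\|_2 .$$
This bound is summable. Hence for $f\in\mathcal D$, $\pi(\nu_n)f\to\Theta f$ in $L^2$ and almost everywhere. Density gives (a).

For (b), it now suffices to prove a weak $(1,1)$ maximal inequality. Put $m=\sum_{j\ge1}2^{-j}\tau_j$. Then $m\ge(1-2/N)m_n+N^{-1}\tau_n$. Expand the powers of the right-hand side, and keep only the terms $m_n^{\,i}\tau_nm_n^{\,j}$ with $0\le i,j<N$. This gives
$$\sum_{k=0}^{2N-1}m^k\ \ge\ (1-2/N)^{2N}N^{-1}\sum_{0\le i,j<N}m_n^{\,i}\tau_nm_n^{\,j}\ \ge\ 2^{-8}N\sigma_n .$$
So $\sigma_n$ is at most $2^9$ times a Cesàro average of the powers of $m$.

The operator $\pi(m)$ is a positive contraction of both $L^1$ and $L^\infty$. By Hopf's maximal inequality [Kr85, §1.6], the supremum of its Cesàro averages of $|f|$ exceeds $\lambda$ on a set of measure at most $\|f\|_1/\lambda$. Therefore
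$$\mu\Big\{\sup_{n\ge2}|\pi(\sigma_n)f|>\lambda\Big\}\le2^9\|f\|_1/\lambda .$$
This extends almost everywhere convergence from $\mathcal D$ to $L^1$. ∎

*Proof of Theorem 5.2.* Put $\phi_0=f_0$ and $\phi_n=f_n-\pi(\tau_n)f_{n-1}$. Since $\sum_{j\le n}\int\phi_j\,d\mu=\int f_n\,d\mu$,
$$\sum_{j\le n}\|\phi_j\|_1=2\sum_{j\le n}\|\phi_j^+\|_1-\int f_n\,d\mu ,$$
which is bounded in $n$. Thus $\Phi=\sum_j|\phi_j|$ is integrable. Put $\phi=\sum_j\phi_j$. We show that $f_n\to\Theta\phi$.

For $0\le j<n$ put $\tau_{n,j}=\tau_n\tau_{n-1}\cdots\tau_{j+1}$. By induction,
$$f_n=\phi_n+\sum_{j<n}\pi(\tau_{n,j})\phi_j .\tag{5.2}$$
The measure $\tau_{n-1}\cdots\tau_{j+1}$ is supported in $K_n$, so
$$\|\tau_{n,j}-\tau_n\|_*\le\epsilon_n,\qquad\operatorname{supp}\tau_{n,j}\subset K_{n+1}.\tag{5.3}$$
By Lemma 5.3(a), $\pi(\tau_{n,j})\phi_j\to\Theta\phi_j$ in $L^1$ for each $j$. Since $\sum_j\|\phi_j\|_1<\infty$, (5.2) gives $f_n\to\Theta\phi$ in $L^1$.

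For pointwise convergence, we claim that
$$\sum_{j<n}\pi(\tau_{n,j}-\sigma_n)\phi_j\longrightarrow0\quad\text{almost everywhere.}\tag{5.4}$$
Put $\lambda_n=2^n|K_n|$, an increasing sequence. Split every $\phi_j$ in (5.4) into its restrictions to the three sets
$$\{\Phi\le\lambda_n\},\qquad\{\lambda_n<\Phi\le\lambda_{n+1}\},\qquad\{\Phi>\lambda_{n+1}\}.$$
This splits the sum in (5.4) into three parts.

1. By (5.1) and (5.3), $\|\tau_{n,j}-\sigma_n\|_*\le2\epsilon_n$. So the first part has $L^2$ norm at most $2n\epsilon_n\lambda_n=2n2^{-n}$, which is summable.
2. The second part has $L^1$ norm at most $2\int_{\{\lambda_n<\Phi\le\lambda_{n+1}\}}\Phi\,d\mu$. These sets are disjoint for different $n$, so this bound is also summable.
3. The third part vanishes outside $\bigcup_{g\in K_{n+1}}g\{\Phi>\lambda_{n+1}\}$. This set has measure at most $|K_{n+1}|\,\|\Phi\|_1/\lambda_{n+1}=2^{-n-1}\|\Phi\|_1$, so the Borel–Cantelli lemma applies.

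Each part therefore tends to $0$ almost everywhere, and (5.4) follows.

Since $\phi_n\to0$ almost everywhere, (5.2) and (5.4) give
$$f_n=\pi(\sigma_n)\phi-\pi(\sigma_n)\sum_{j\ge n}\phi_j+o(1)\quad\text{almost everywhere.}$$
The first term tends to $\Theta\phi$ by Lemma 5.3(b). By the same lemma, for every $k$,
$$\limsup_n\Big|\pi(\sigma_n)\sum_{j\ge n}\phi_j\Big|\le\Theta\sum_{j\ge k}|\phi_j|\quad\text{almost everywhere.}$$
The right-hand side decreases to $0$ almost everywhere as $k\to\infty$. ∎

### 5.2. Proof of Theorem 5.1

Information functions are not pointwise subadditive, but the error is small. The following lemma is a pointwise form of Shearer's inequality. Fix $\mathcal P$ with $H(\mathcal P)<\infty$, and write $\iota_F=\mathcal J(\mathcal P^F)/|F|$.

**Lemma 5.4.** *Let $E,F\subset\Gamma$ be finite and non-empty, let $\tau$ be a finitely supported probability measure, and put $\kappa=\|\beta_F-\tau\beta_E\|_1$. Then*
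$$\big\|(\iota_F-\pi(\tau)\iota_E)^+\big\|_1\le\kappa H(\mathcal P)+\frac1{|F|},\qquad\frac{H(\mathcal P^F)}{|F|}\le\frac{H(\mathcal P^E)}{|E|}+\kappa H(\mathcal P).$$

*Proof.* Consider finitely many finite sets $E_i\subset\Gamma$ with weights $w_i>0$ such that $\sum_iw_i1_{E_i}\ge1$ on $F$. Put
$$G=\mathcal J(\mathcal P^F)-\sum_iw_i\,\mathcal J(\mathcal P^{E_i}).$$
We first show that $\int e^G\,d\mu\le1$. Replacing $E_i$ by $E_i\cap F$ only increases $G$, so we may assume that $E_i\subset F$.

For functions $\xi:F\to\mathcal P$, and any non-negative summable functions $p_i$ of the restrictions $\xi|_{E_i}$, we have
$$\sum_\xi\prod_ip_i(\xi|_{E_i})^{w_i}\le\prod_i\Big(\sum p_i\Big)^{w_i}.\tag{5.5}$$
To see this, sum over one coordinate at a time. At each step use the inequality
$$\sum_y\prod_ia_i(y)^{w_i}\le\prod_i\Big(\sum_ya_i(y)\Big)^{w_i},$$
where the products run over the factors involving that coordinate, whose weights total at least $1$. This inequality holds because, after normalizing $\sum_ya_i(y)=1$, one may decrease the weights until they total $1$ and apply Hölder's inequality.

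Now let $p_i(\xi|_{E_i})=\mu\big(\bigcap_{g\in E_i}g\,\xi(g)\big)$. The integral of $e^G$ over the atom of $\mathcal P^F$ labelled by $\xi$ is at most $\prod_ip_i(\xi|_{E_i})^{w_i}$. So (5.5) gives $\int e^G\,d\mu\le1$. Consequently $\|G^+\|_1\le1$ and, by Jensen's inequality, $\int G\,d\mu\le0$.

Put $\zeta=(\beta_F-\tau\beta_E)^+$, a measure of mass at most $\kappa$. Apply the above to the sets $gE$ with weights $|F|\tau(g)/|E|$, together with the singletons $\{g\}$ with weights $|F|\zeta(g)$, omitting zero weights. The total weight at a point of $F$ is the value there of $|F|(\tau\beta_E+\zeta)$, which is at least $1$. In this case
$$G/|F|=\iota_F-\pi(\tau)\iota_E-\pi(\zeta)\mathcal J(\mathcal P).$$
Since $\|\pi(\zeta)\mathcal J(\mathcal P)\|_1\le\kappa H(\mathcal P)$, both assertions follow. ∎

*Proof of Theorem 5.1.* Let $(F_n)$ be admissible with rapid sequence $(\tau_n)$, and put $f_n=\iota_{F_n}\ge0$. By Lemma 5.4 and Definition 3.2, the hypotheses of Theorem 5.2 hold. ∎

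## 6. Proofs of the main results

All the constructions are inductive. At step $n$, the measures $\tau_1,\dots,\tau_{n-1}$ have been chosen, so $K_n$ and $\epsilon_n$ are known.

### 6.1. Exhaustions and almost balls

*Proof of Theorem 2.5.* Given $F_{n-1}$, put $\theta_n=2^{-n-1}\eta/|F_{n-1}|$. Take $V$ and $\delta$ from Proposition 4.2, applied to $F_{n-1}$, $K_n$ and $\epsilon_n$. We choose a finite set $R_n\supset F_{n-1}\cup\{\gamma_n\}$ and a set $W$, large enough for the proposition, such that
$$\delta|W|\ge|R_n|/\theta_n .\tag{6.1}$$
In a general group, take $R_n=F_{n-1}\cup\{\gamma_n\}$ and any sufficiently large $W$. Let $C_n$ be the resulting set, and put
$$\tau_n=\beta_{C_n},\qquad F_n=C_nF_{n-1}\cup R_n .$$

The sequence $(\tau_n)$ is rapid. By (6.1), $|F_n|\ge2^n$ and $|F_n\setminus C_nF_{n-1}|\le\theta_n|F_n|$. The translates $cF_{n-1}$ are disjoint, so $\tau_n\beta_{F_{n-1}}=\beta_{C_nF_{n-1}}$. Hence
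$$\|\beta_{F_n}-\tau_n\beta_{F_{n-1}}\|_1\le2\theta_n=2^{-n}\eta/|F_{n-1}|.\tag{6.2}$$
Thus $(F_n)$ is increasing, exhausting and admissible. By Theorem 5.1 it is an SMB sequence.

Suppose now that $\Gamma$ is finitely generated with $b=\operatorname{gr}(\Gamma)>0$. We choose $R_n$ and $W$ so that (2.1) holds. Take $s$ with $V\cup F_{n-1}\subset B_s$, and an integer $k\ge1$ with $e^{bk/2}\ge1/(\delta\theta_n)$. There are arbitrarily large $r$ with
$$|B_{r+k}|\ge e^{bk/2}|B_r|,$$
since otherwise $\operatorname{gr}(\Gamma)\le b/2$. Choose such an $r=r_n\ge n$ so large that $\omega(r_n)\ge k+3s$, that $B_{r_n}\supset F_{n-1}\cup\{\gamma_n\}$, and that $B_{r_n+k}$ is large enough for Proposition 4.2. Take $R_n=B_{r_n}$ and $W=B_{r_n+k}$. Then (6.1) holds, and
$$B_{r_n}\subset F_n\subset VWVF_{n-1}\cup B_{r_n}\subset B_{r_n+k+3s}.$$
This gives (2.1).

(a) By the second inequality of Lemma 5.4 and (6.2),
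$$\mathfrak h_{\mathcal P}\le\frac{H(\mathcal P^{F_n})}{|F_n|}+H(\mathcal P)\sum_{j>n}\frac{2^{-j}\eta}{|F_{j-1}|}\le\frac{H(\mathcal P^{F_n})+2^{-n}\eta H(\mathcal P)}{|F_n|}.$$

(b) Independence clearly implies $\mathfrak h_{\mathcal P}=H(\mathcal P)$. For the converse, the quantity $|F|H(\mathcal P)-H(\mathcal P^F)$ is non-negative and non-decreasing in $F$. It vanishes exactly when the partitions $g\mathcal P$, $g\in F$, are independent. If $\mathfrak h_{\mathcal P}=H(\mathcal P)$, then by (a) it tends to $0$ along the exhaustion $(F_n)$. Hence it vanishes for every finite $F$.

(c) Put $v_n=f_{F_n}/|F_n|$. Subadditivity gives $\|v_n^+\|_1\le\|f_{\{e\}}\|_1$. Since $\int v_n\,d\mu$ is bounded below, $\sup_n\|v_n\|_1<\infty$. Partition $F_n$ into the sets $cF_{n-1}$, $c\in C_n$, and the singletons of $R'=F_n\setminus C_nF_{n-1}$. This gives
$$v_n\le\Big(1-\frac{|R'|}{|F_n|}\Big)\pi(\tau_n)v_{n-1}+\frac1{|F_n|}\sum_{g\in R'}\pi(g)f_{\{e\}} .$$
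Therefore
$$\|(v_n-\pi(\tau_n)v_{n-1})^+\|_1\le\theta_n\big(\|v_{n-1}\|_1+\|f_{\{e\}}\|_1\big),$$
which is summable. Apply Theorem 5.2. ∎

*Proof of Theorem 2.2.* If $\operatorname{gr}(\Gamma)>0$, this is contained in Theorem 2.5. If $\operatorname{gr}(\Gamma)=0$, then $\liminf_r|B_{r+k}|/|B_r|=1$ for every $k$, and we use the balls themselves.

Put $F_0=\{e\}$ and $r_0=0$. At step $n$, take $s$ with $K_n\subset B_s$. Choose $r_n>r_{n-1}$ such that
$$|B_{r_n}|\ge2^n,\qquad|B_{r_n+2s}|\le(1+\epsilon_n/2)|B_{r_n}|.$$
Put $F_n=B_{r_n}$ and $\tau_n=\beta_{F_n}$. Then $\|g\tau_nh-\tau_n\|_1\le\epsilon_n$ for $g,h\in K_n$, so $(\tau_n)$ is rapid. Since $F_{n-1}\subset K_n$, we also have $\|\beta_{F_n}-\tau_n\beta_{F_{n-1}}\|_1\le\epsilon_n$. So $(F_n)$ is admissible, and Theorem 5.1 applies. ∎

### 6.2. Metric balls

If $\Gamma$ is non-amenable with amenable radical $N$, then $Q=\Gamma/N$ is non-amenable and has no non-trivial amenable normal subgroup. The elements of $Q$ with finite conjugacy class form a normal subgroup. It is amenable, because each of its finitely generated subgroups has a centre of finite index. So this subgroup is trivial and $Q$ is ICC. We apply Proposition 4.4 to the quotient map $\Gamma\to Q$.

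*Proof of Theorem 2.4(a).* Put $E_0=F_0=\{e\}$. At step $n$, put $R_n=F_{n-1}^2\cup\{\gamma_n,\gamma_n^{-1}\}$. We choose a symmetric set $E_n$ with $|E_n|\ge2^n|R_n|$, and a measure $\tau_n$, as follows.

- If $\Gamma$ is amenable, the action of $\Gamma\times\Gamma$ on $\Gamma$ by left and right translation has Følner sets. The union of such a set with its inverse is a symmetric two-sided Følner set. So we can choose $E_n$, as large as required, with $\|g\beta_{E_n}h-\beta_{E_n}\|_1\le\epsilon_n$ for $g,h\in K_n$. Put $\tau_n=\beta_{E_n}$. Since $E_{n-1}\subset K_n$, we have $\|\beta_{E_n}-\tau_n\beta_{E_{n-1}}\|_1\le\epsilon_n$.
- If $\Gamma$ is non-amenable, apply Proposition 4.4 to $E_{n-1}$, $K_n$, $\epsilon_n$ and a sufficiently large transversal set $W$. Put $E_n=E_{n-1}CE_{n-1}$ and $\tau_n=\beta_{E_{n-1}}\beta_C$. Then $E_n$ is symmetric and transversal, and $\beta_{E_n}=\tau_n\beta_{E_{n-1}}$.

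Put $F_n=E_n\cup R_n$. In both cases $(E_n)$ is admissible. By Remark 3.3 so is $(F_n)$, and it is therefore an SMB sequence. In the amenable case it is also a Følner sequence.

The sets $F_n$ are symmetric, contain $e$, exhaust $\Gamma$, and satisfy $F_{n-1}^2\subset F_n$. Put $\ell(g)=\min\{n:g\in F_n\}$. For $g,h\ne e$,
$$\ell(gh)\le\max(\ell(g),\ell(h))+1\le\ell(g)+\ell(h).$$
Hence $d(g,h)=\ell(g^{-1}h)$ is a proper left-invariant metric, and its ball of radius $n$ about $e$ is $F_n$. ∎

*Proof of Theorem 2.4(b).* Since $Q$ is non-amenable, $0<\operatorname{gr}(Q)\le\operatorname{gr}(\Gamma)$. In particular $\Lambda>1$. Choose numbers
$$\operatorname{gr}(\Gamma)<t_0<t_1<t_2<\dots<\Lambda\operatorname{gr}(Q).$$
We construct symmetric transversal sets $E_n$, starting with $E_0=\{e\}$, and integers $0=r_0<r_1<r_2<\cdots$.

Give each generator cost $1$, and each element of $E_j$, $j\ge1$, cost $r_j$. Let $\ell_n(g)$ be the least total cost of writing $g$ as a product of generators and elements of $E_1,\dots,E_n$. We maintain the condition
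$$\Sigma_n:=\sum_{g\in\Gamma}e^{-t_n\ell_n(g)}<\infty .$$
It holds for $n=0$, because $\ell_0$ is the word length and $t_0>\operatorname{gr}(\Gamma)$.

At step $n$, take $V$ and $\delta$ from Proposition 4.4, applied to $E_{n-1}$, $K_n$ and $\epsilon_n$. Take $s$ with $E_{n-1}V\cup VE_{n-1}\subset B_s$, and fix $t\in(t_{n-1},t_n)$. Since $t<\Lambda\operatorname{gr}(Q)$, for every large integer $r$ the ball $B_{\Lambda r-2s}$ contains a transversal set $W$ with $|W|=\lceil e^{tr}\rceil$. Let $C$ be the resulting set, and put
$$E_n=E_{n-1}CE_{n-1},\qquad\tau_n=\beta_{E_{n-1}}\beta_C .$$
Then, with a constant $c$ independent of $r$,
$$E_n\subset B_{\Lambda r},\qquad\delta e^{tr}\le|E_n|\le c\,e^{tr}.$$
On the other hand, $|\{\ell_{n-1}\le r\}|\le\Sigma_{n-1}e^{t_{n-1}r}$. We may therefore fix $r=r_n>r_{n-1}$ so large that
$$|E_n|\ge2^n\,|\{\ell_{n-1}\le r_n\}|,\qquad|E_n|\,e^{-t_nr_n}\,\Sigma_{n-1}\le\tfrac12 .\tag{6.3}$$

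Every $g$ can be written as $g_0x_1g_1\cdots x_kg_k$ with $x_i\in E_n$ and $\ell_n(g)=kr_n+\sum_i\ell_{n-1}(g_i)$. Since $t_n>t_{n-1}$, the second inequality in (6.3) gives
$$\Sigma_n\le\sum_{k\ge0}\Sigma_{n-1}^{\,k+1}\big(|E_n|e^{-t_nr_n}\big)^k<\infty .$$
This completes the induction.

Put $\ell=\min_n\ell_n$ and $d(g,h)=\ell(g^{-1}h)$. The function $\ell$ is symmetric and subadditive, and $\ell\le\ell_0$. Every allowed factor has word length at most $\Lambda$ times its cost, so $\ell_0\le\Lambda\ell$. Thus $d$ is a left-invariant metric with $d\le d_S\le\Lambda d$.

A product of total cost at most $r_n$ either is a single factor from $E_n$, or has no factor from any $E_j$ with $j\ge n$. So the $d$-ball of radius $r_n$ about $e$ is
$$E_n\cup\{\ell_{n-1}\le r_n\}.$$
The sequence $(E_n)$ is admissible. By the first inequality in (6.3) and Remark 3.3, so is this sequence of balls. Apply Theorem 5.1. ∎

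## 7. The error term cannot be bounded

*Proof of Proposition 2.3.* The ball of radius $r$ in $\mathbb F_2$ has $2\cdot3^r-1$ elements. Hence in $\Gamma=\mathbb F_2\times\mathbb Z$,
$$|B_r\cap(\mathbb F_2\times\{0\})|\ge3^r,\qquad|B_r|\le\sum_{j\in\mathbb Z}2\cdot3^{r-|j|}=4\cdot3^r .$$
If $B_r\subset F\subset B_{r+k}$, then at least a proportion $(4\cdot3^k)^{-1}$ of $F$ lies in $\mathbb F_2\times\{0\}$.

Fix an integer $q>4\cdot3^k$, and give $X=\mathbb Z/q\mathbb Z\times\{1,2\}^\Gamma$ the uniform product measure. Let $g=(w,j)$ act by $g(z,\xi)=(z+j,g\xi)$, where $(g\xi)(h)=\xi(g^{-1}h)$. This is the product of an ergodic action and a Bernoulli action, so it is ergodic. Let $\mathcal P$ have the three atoms
$$\{z\ne0\},\qquad\{z=0,\ \xi(e)=1\},\qquad\{z=0,\ \xi(e)=2\}.$$

Put $F(z)=\{(w,j)\in F:j\equiv z\bmod q\}$. The atom of $\mathcal P^F$ containing $(z,\xi)$ consists of the points $(z',\xi')$ with $F(z')=F(z)$ and $\xi'=\xi$ on $F(z)$. Therefore
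$$|F(z)|\log2\ \le\ \mathcal J(\mathcal P^F)(z,\xi)\ \le\ |F(z)|\log2+\log q .$$
Integrating gives $H(\mathcal P^{F_n})/|F_n|\to q^{-1}\log2$. But on the set $\{z=0\}$, which has measure $1/q$,
$$\frac{\mathcal J(\mathcal P^{F_n})}{|F_n|}\ge\frac{\log2}{4\cdot3^k}>\frac{\log2}q\qquad\text{for all }n.$$
So the normalized information functions do not converge in $L^1$ to a constant. Since the action is ergodic, $(F_n)$ is not an SMB sequence. ∎
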